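\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand\Bk{\mathbf k}
\newcommand\BA{\mathbf A}
\newcommand\BP{\mathbf P}
\newcommand\BD{\mathbf D}
\newcommand\BZ{\mathbf Z}
\newcommand\CO{\mathcal O}
\newcommand\SF{\mathscr F}
\newcommand\SG{\mathscr G}
\newcommand\SR{\mathscr R}
\newcommand\SV{\mathscr V}
\newcommand\SA{\mathscr A}
\newcommand\SN{\mathscr N}
\newcommand\la{\lambda}
\newcommand\vG{\varGamma}
\newcommand\vL{\varLambda}
\newcommand\vS{\varSigma}
\newcommand\iv{^{-1}}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\ol{\overline}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\codim{\operatorname{codim}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\Alt{\operatorname{Alt}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
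\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand\para{\par\medskip\refstepcounter{thm}\textbf{\thethm.}\ }
\newcommand\rem{\par\medskip\refstepcounter{thm}\noindent\textbf{Remark \thethm.}\ }
\newcommand\stm[2]{\par\medskip\noindent(#1) \ #2\par\medskip}

\begin{document}
\title[Loop spaces of spherical varieties]
{Normality of orbit closures \\ in loop spaces of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth affine spherical variety for a reductive group $G$ over an
algebraically closed field $\Bk$. Assume that the generic stabilizer of a Borel
subgroup is connected (if $\ch\Bk>0$, we need a more precise form of this
condition). We consider the closures, in the loop space of $X$, of the Iwahori
orbits of loops in the open $G$-orbit. We show that they are all normal if and
only if $\Pic(X)\otimes\Bk=0$, and that they then have rational singularities
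if $\ch\Bk=0$. When $X$ is a group, this gives the normality of affine Schubert
varieties together with its known failure in small characteristic. The proof
uses neither Frobenius splitting nor classification. It applies in particular
to the symmetric spaces in characteristic 2 studied by Dong, Shoji and Yang.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\para
The Springer correspondence attaches to an irreducible representation of a Weyl
group an intersection cohomology complex on the closure of a nilpotent orbit.
Kato [K1] found such a correspondence for the exotic nilpotent cone. Dong, Shoji
and Yang [DSY] found one for symmetric spaces attached to $G=GL_N$ in
characteristic 2, where the fixed point subgroup $G^{\theta}$ is $Sp_{2n}$ for
both $N=2n$ and $N=2n+1$. These results concern the topology of the closures.
It is natural to ask also about their local rings, and first of all whether
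they are normal.

For the nilpotent cone of $GL_n$, Lusztig [L] showed that the orbit closures
are open pieces of affine Schubert varieties. For a symmetric space, or more
generally a spherical $G$-variety $X$, the counterpart of an affine Schubert
variety is the closure of an orbit of an Iwahori subgroup of $G(\Bk((t)))$ in
the loop space $LX$. The singularities of the exotic cone occur in this way
(see Section 5). These closures are also the supports of the sheaves on the
automorphic side of the local relative Langlands duality of [BZSV]. This paper
deals with their normality.

\para
If $X$ is a group, the answer is known. Affine Schubert varieties of a simply
connected group are normal, by Kumar [Ku], Mathieu [M] and Faltings [F]. This
extends to groups for which $\ch\Bk$ does not divide the order of the
fundamental group of the derived group (Pappas and Rapoport [PR]), and it fails
in the remaining cases (Haines, Louren\c co and Richarz [HLR]).

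For symmetric spaces in odd characteristic, Chen and Yi [CY1] constructed
transversal slices to the Iwahori orbits in $LX$, and proved purity and parity
vanishing for the intersection cohomology; see [CY2] for twisted cases. In the
finite dimensional situation, Brion [B1, B2] proved that a multiplicity-free
subvariety $Y$ of a $G$-variety, stable under a Borel subgroup, is normal if
$GY$ is normal and $Y$ contains no $G$-orbit. His proof is a descending
induction starting from $GY$. In a loop space there is in general no largest
orbit from which to start.

\para
Let $G$ be a connected reductive group over an algebraically closed field $\Bk$
of any characteristic, and $X$ a smooth irreducible affine $G$-variety. Our
hypothesis is the following.
\stm{0.3.1}{There exist a maximal torus $T$ of $G$, a subtorus $S\subset T$, a
parabolic subgroup containing $T$ with unipotent radical $U$, and $x_0\in X$,
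such that the map $US\to X$, $b\mapsto bx_0$, is an open immersion.}
If $\ch\Bk=0$, this holds whenever a Borel subgroup has an open orbit in $X$
with connected stabilizers. Indeed, by the local structure theorem [BLV], that
orbit is isomorphic to $U\times T/T_{x_0}$ for suitable $U,T,x_0$. The
connectedness means that $T_{x_0}$ is a torus, and we take for $S$ a complement
to it. This connectedness is the condition imposed on spherical varieties in
[BZSV].

Put $K=\Bk((t))$, and let $X^{\bullet}$ be the open $G$-orbit in $X$. Assuming
(0.3.1), we prove the following in Theorem 4.4.
\stm{0.3.2}{{\it The closures in $LX$ of the Iwahori orbits in $X^{\bullet}(K)$
are all normal if and only if $\Pic(X)\otimes_{\BZ}\Bk=0$.}}
\stm{0.3.3}{{\it If $\ch\Bk=0$ and $\Pic(X)$ is finite, these closures have
rational singularities. In particular they are Cohen--Macaulay.}}
The closures are infinite dimensional, but \'etale locally each is the product
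of a variety and an affine space, and the statements refer to that variety. The
closures of $G(\Bk[[t]])$-orbits are among them. We do not prove the
Cohen--Macaulay property in positive characteristic.

\para
Section 5 illustrates the theorem. For $X$ a group, (0.3.2) is the criterion
recalled in 0.2. The theorem applies to both of the spaces $G/G^{\theta}$ of
[DSY]. It also has finite dimensional specializations, such as the closures of
Borel orbits in $X$ (including those which contain a $G$-orbit), the components
of jet schemes of $G$-stable subschemes of $X$, and the orbit closures in the
enhanced and exotic nilpotent cones.

\para
The proof has two parts. Suppose that some closure $Y$ is not normal. We
enlarge $Y$ by a sequence of minimal parahoric subgroups, chosen so that in the
limit it becomes stable under $U(K)$. The step used here is that of Seshadri
[Se] and Brion. For a suitable choice of $Y$, it shows that functions on the
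normalization extend, near a given point, from each stage to the next. Passing
to a limit of normalizations is an idea that appears in [F].

In the second part, which contains the main new point, we determine the
functions which extend indefinitely (Proposition 3.6). We restrict them to a
slice consisting of polynomial curves $y:\BA^1\to X$. An approximation argument
in a Tate algebra shows that such a function is, up to a regular function, a
polynomial in the divisors which $y$ cuts out on the boundary of $USx_0$. These
divisors depend regularly on $y$ exactly when $\Pic(X)\otimes\Bk=0$. Slices of
this kind are familiar from affine Grassmannians and from [CY1]. The map to
divisors and its local nature are borrowed from the theory of zastava spaces
([FM], [SW]).

\par\bigskip\noindent
{\bf Some notations:}
\par\medskip
We put $O=\Bk[[t]]$, $K=\Bk((t))$ and $\tau=t\iv$. For a cocharacter $\la$ we
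write $t^{\la}=\la(t)$. The normalization of a reduced scheme $Y$ is denoted by
$\wt Y$. The formal neighbourhood $\wh Y$ of a $\Bk$-point is regarded as a
functor on Artin local $\Bk$-algebras. We put
$\BA^{\infty}=\Spec\Bk[w_1,w_2,\dots]$, and denote by $\BD^n$ the formal
neighbourhood of $0$ in $\BA^n$, for $n\le\infty$.

\par\bigskip\noindent
{\bf Contents}
\par\medskip\noindent
0. \ Introduction \\
1. \ Cylinders in loop spaces \\
2. \ Standard cylinders \\
3. \ Slices of polynomial loops \\
4. \ Normality and rational singularities \\
5. \ Symmetric spaces and nilpotent cones

\section{Cylinders in loop spaces}

\para
Let $X$ be a smooth irreducible affine $G$-variety of positive dimension,
embedded as a closed $G$-stable subvariety of a $G$-module $E$. The loop space
$LX$ is the functor $A\mapsto X(A((t)))$ on $\Bk$-algebras. We regard an
$O$-lattice $\vL\subset E(K)$ as an infinite dimensional affine space over
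$\Bk$. Then $L_{\vL}=LX\cap\vL$ is an affine scheme.

A {\it cylinder} is a closed subset of some $L_{\vL}$ defined by finitely many
equations, with its reduced scheme structure. The group $G(K)$ carries
cylinders to cylinders. The $\Bk$-points of a cylinder form an open subset of
$X(K)$ for the $t$-adic topology.

\para
We use the following theorem of Drinfeld ([D, Theorem 6.3]; see also [CY1]). It
is obvious if $X$ is a vector space.
\stm{1.2.1}{Each $L_{\vL}$ has an \'etale covering by finitely many schemes of
the form $Y^{\flat}\times\BA^{\infty}$, with $Y^{\flat}$ affine of finite type
over $\Bk$.}
Finitely many equations involve only finitely many coordinates of
$\BA^{\infty}$, and these can be moved into $Y^{\flat}$. Hence every cylinder
$Y$ has such a covering, with $Y^{\flat}$ reduced. We call its members
{\it charts}. In the same way, after enlarging $Y^{\flat}$, a reduced closed
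subscheme of $\BP^1\times Y$ defined set-theoretically by finitely many
equations comes on each chart from a subscheme of $\BP^1\times Y^{\flat}$.

The following facts are read off from the charts. A cylinder has finitely many
irreducible components, and they are cylinders. The $\Bk$-points are dense in
any constructible subset of a cylinder, and the closure of such a subset is a
cylinder. The normalization $\wt Y\to Y$ is finite, and is given on a chart by
$\wt{Y^{\flat}}\times\BA^{\infty}$. For irreducible cylinders $Z\subset Y$, the
dimension of the local ring of $Y$ at the generic point of $Z$ is finite and
can be computed in $Y^{\flat}$. We denote it by $\codim(Z,Y)$.

\begin{lem}
Let $y$ be a $\Bk$-point of a cylinder $Y$, lifted to a chart
$Y^{\flat}\times\BA^{\infty}$. Assume that
$\wh Y\simeq\wh W\times\BD^{\infty}$ at $y$, where $W$ is a pointed scheme of
finite type. Then there is a linear embedding $\BD^n\subset\BD^{\infty}$, with
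$n$ finite, such that the induced map $\wh W\times\BD^n\to\wh{Y^{\flat}}$ is
formally smooth.
\end{lem}

\begin{proof}
The map $q:\wh W\times\BD^{\infty}\to\wh{Y^{\flat}}$ is formally smooth. Choose
$\BD^n$ so that the restriction of $q$ is still surjective on tangent spaces.
Let $A'\to A$ be a small extension. Suppose given an $A$-point $p$ of
$\wh W\times\BD^n$, and a lift of $q(p)$ to $A'$. Since $q$ is formally smooth,
the $\wh W$-component of $p$ lifts, so $p$ has a lift in $\wh W\times\BD^n$. We
can correct this lift by a tangent vector so that it maps to the given one.
\end{proof}

\para
In Lemma 1.3, the ring of $\wh W\times\BD^n$ is a power series ring over that
of $\wh{Y^{\flat}}$. So $W$ is reduced at its base point. It is normal there,
or equidimensional there, or has a rational singularity there (if $\ch\Bk=0$),
if and only if the same holds for $Y^{\flat}$. Since normalization of varieties
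commutes with completion, the pull-back of $\wt Y$ to $\wh W$ is the
normalization of $\wh W$.

Taking $W$ from a second chart, we see that these three properties do not
depend on the chart. We regard them as properties of $Y$ at $y$. The locus
where one of them fails is a cylinder.

\para
Fix a maximal torus $T$. By an Iwahori subgroup we mean one attached to an
alcove in the apartment of $T$; every Iwahori subgroup of $G(K)$ is conjugate
to these. Such a group $J$ is a connected pro-algebraic group containing
$T(O)$. Let $P\supset J$ be a parahoric subgroup with $P/J\simeq\BP^1$, and $Y$
a $J$-stable irreducible cylinder. Put
\begin{equation*}
P*Y=\{(pJ,y)\in P/J\times LX\mid p\iv y\in Y\},
\end{equation*}
with the reduced structure, and let $\pi:P*Y\to PY$ be the second projection.
There are $P$-stable lattices $\vL'\subset\vL$ such that $Y$ is the inverse
image in $L_{\vL}$ of a closed $J$-stable subset of $\vL/\vL'$. Hence $P*Y$ is
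defined by finitely many equations, and $PY$ is an irreducible cylinder.

Let $a\mapsto x(a)$ be the affine root subgroup of $P$ not contained in $J$.
Then
\begin{equation*}
\tag{1.5.1}
\BA^1\times Y\to P*Y,\qquad (a,y)\mapsto(x(a)J,x(a)y)
\end{equation*}
is an open immersion, and the $P$-translates of its image cover $P*Y$. The
fibre $\pi\iv(y)$ is finite unless $Py\subset Y$. We say that $P$ {\it raises}
$Y$ if $PY\ne Y$; then $\pi$ is generically finite. Since $P*Y$ is closed in
$\BP^1\times PY$, we have
\begin{equation*}
\tag{1.5.2}
R^1\pi_*\CO_{P*Y}=0,\qquad R^i\pi_*=0\ \text{ on quasi-coherent sheaves for }
i\ge2.
\end{equation*}

\section{Standard cylinders}

\para
From now on we assume (0.3.1). Put $R=US$ and $X^{\circ}=Rx_0$. Since
$X^{\circ}$ is affine, its complement $D$ is a union of prime divisors
$D_1,\dots,D_r$. For a character $\chi$ of $S$, put $f_{\chi}(usx_0)=\chi(s)$.
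Define cocharacters $\nu_i$ of $S$ by letting $\langle\nu_i,\chi\rangle$ be the
order of $f_{\chi}$ along $D_i$. We have $\Pic(X^{\circ})=0$, and the units on
$X^{\circ}$ are the scalar multiples of the $f_{\chi}$. So $\Pic(X)$ is the
cokernel of the map $\chi\mapsto(\langle\nu_i,\chi\rangle)_i\in\BZ^r$, and we
obtain
\stm{2.1.1}{$\Pic(X)\otimes\Bk=0$ if and only if $\nu_1,\dots,\nu_r$ are
linearly independent in $\Lie S$. In that case $\Pic(X)$ is finite, of order
invertible in $\Bk$.}
The ideal of $D$ contains an eigenvector of the connected solvable group $R$.
We fix one, $f$, with $f(x_0)=1$. It is one of the $f_{\chi}$, and
$X^{\circ}=\{f\ne0\}$.

\para
Choose finitely many of the $f_{\chi}$, regular on $X$ and including $f$, whose
characters generate the character group of $S$. Let $Y$ be an irreducible
cylinder. Since $Y(\Bk)$ is $t$-adically open, it meets $X^{\circ}(K)$. For each
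chosen $f_{\chi}$, take the lowest coefficient of the Laurent series
$f_{\chi}(y)$ which does not vanish identically on $Y$. Let $g_Y$ be the
product of these coefficients, and put $Y^{\circ}=\{y\in Y\mid g_Y(y)\ne0\}$.

There is a unique cocharacter $\la$ of $S$, the {\it type} of $Y$, such that
the points of $Y^{\circ}$ are the points of $Y$ of the form
\begin{equation*}
\tag{2.2.1}
y=ust^{\la}x_0,\qquad u\in U(K),\ s\in S(O).
\end{equation*}
By (0.3.1), the map $y\mapsto(u,s)$ is a closed immersion of $Y^{\circ}$ into
$LU\times S(O)$. In particular, $u$ is bounded on $Y^{\circ}$.

Assume that $Y$ is $J$-stable. We say that $Y$ is {\it standard} for $J$ if
$Y^{\circ}=(J\cap U(K))S(O)t^{\la}x_0$. Then $Y^{\circ}$ is isomorphic to the
pro-algebraic group $(J\cap U(K))S(O)$, and $Y$ is stable under the loop
rotation $t\mapsto ct$.

\para
Let $\rho$ be a cocharacter of $T$ which is positive on the roots of $U$ and
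zero on the roots of the corresponding Levi subgroup. Let $\mathfrak a$ be the
alcove of $J$. Join $\mathfrak a+n\rho$ to $\mathfrak a+(n+1)\rho$ by a minimal
gallery, for each $n\ge0$. We obtain a sequence of Iwahori subgroups
$J=J_0,J_1,J_2,\dots$, which we call a {\it gallery} from $J$. Let $P_j$ be the
group generated by $J_j$ and $J_{j+1}$, and put $U_j=J_j\cap U(K)$.

The groups $J_j$ and $J_{j+1}$ are conjugate in $P_j$. The affine root subgroup
of $P_j$ not contained in $J_j$ lies in $U_{j+1}$. The groups $U_j$ increase
strictly, and their union is $U(K)$. These properties are preserved if we
discard the first few terms, or conjugate the gallery by some $t^{\mu}$. (If
$U=\{1\}$, we take $J_j=P_j=J$ for all $j$. Each passage from $j$ to $j+1$
below is then trivial.)

\begin{lem}
Let $Y$ be a $J$-stable irreducible cylinder of type $\la$. Put $Y_0=Y$ and
$Y_{j+1}=P_jY_j$. For all large $j$, the cylinder $Y_j$ is standard for $J_j$,
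of type $\la$, and $P_j$ raises $Y_j$ unless $U=\{1\}$.
\end{lem}

\begin{proof}
By (1.5.1), $Y_j$ is the closure of $U_jY^{\circ}$. For large $j$, the element
$u$ in (2.2.1) lies in $U_j$ for all $y\in Y^{\circ}$. Since $Y_j$ is stable
under $U_jS(O)$, it is the closure of $U_jS(O)t^{\la}x_0$. As $U_j$ is closed
in $LU$, this orbit is $Y_j^{\circ}$. The last assertion follows from
$U_j\ne U_{j+1}$.
\end{proof}

\begin{prop}
\begin{enumerate}
\item[(i)] The $J$-stable irreducible cylinders are exactly the closures of the
orbits $Jy$ with $y\in X^{\bullet}(K)$.
\item[(ii)] If $P$ raises such a cylinder $Y$, then $\pi:P*Y\to PY$ is
birational.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y\in X^{\bullet}(K)$. By (0.3.1), the orbit map $G_K\to X_K$ of $y$ is
smooth, so $Jy$ is $t$-adically open. Hence, for suitable $J$-stable lattices
$\vL'\subset\vL$, it is the set of $\Bk$-points of the inverse image of a
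$J$-orbit in $\vL/\vL'$. This inverse image is constructible, so $\ol{Jy}$ is a
cylinder by 1.2. The same argument applies to orbits of parahoric subgroups.

For a $J$-stable irreducible cylinder $Y$, consider the following property.
\stm{2.5.1}{There exist $y\in Y(\Bk)$, a purely transcendental extension $F$ of
the function field $\Bk(Y)$, and $b\in J(F)$, such that $by$ is the generic
point of $Y$, regarded as an $F$-point.}
It implies that $Jy$ is dense in $Y$, and so $y\in X^{\bullet}(K)$. It holds if
$Y$ is standard, with $y=t^{\la}x_0$.

Assume that $P$ raises $Y$, and that $PY$ satisfies (2.5.1) with data
$y',F,b$. The fibre of $\pi$ over $by'$ is the spectrum of
$\Bk(P*Y)\otimes_{\Bk(PY)}F$, which is a field, finite over $F$. By
equivariance this fibre is isomorphic to $\pi\iv(y')\otimes_{\Bk}F$. Since
$\Bk$ is algebraically closed, $\pi\iv(y')$ is a single reduced point
$(pJ,y')$. Hence $\pi$ is birational.

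Put $y=p\iv y'\in Y(\Bk)$. Then $(bpJ,bpy)$ is the generic point of $P*Y$. By
(1.5.1) we have $\Bk(P*Y)=\Bk(Y)(a)$ and $bp=x(a)b'$, where $b'\in J(F)$ and
$b'y$ is the generic point of $Y$. So $Y$ satisfies (2.5.1).

Now take any $Y$, and form the sequence $Y_j$ of Lemma 2.4. For large $j$,
(2.5.1) holds for $(J_j,Y_j)$. If it holds for $(J_{j+1},Y_{j+1})$, it holds
for $(J_j,Y_{j+1})$ by conjugation in $P_j$, and so for $(J_j,Y_j)$ by the
above. Thus (2.5.1) holds for every $Y$, which proves (i). Applying it to $PY$,
we obtain (ii).
\end{proof}

\section{Slices of polynomial loops}

\para
Put $\BA^1=\Spec\Bk[\tau]$. Let $\vS\subset LX$ be the closed ind-subscheme of
maps $y:\BA^1\to X$ taking the value $x_0$ at $\tau=0$. The group $\vG$ of maps
$\gamma:\BA^1\to U$ with $\gamma(0)=1$ acts on $\vS$. By a {\it polynomial
function} on $\vS$ we mean a polynomial in the coordinates of the coefficients
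of $y\in E[\tau]$. These functions are graded by loop rotation, the coefficient
of $\tau^d$ having degree $d$.

For a point $y$ of $\vS$ over a field, let $\phi_i$ be the polynomial in $\tau$
with constant term 1 which defines the divisor $y^*D_i$. Put
$\delta(y)=(\phi_1,\dots,\phi_r)$. It is invariant under $\vG$. Comparing the
divisors of the functions $f_{\chi}(y)$, we get
\begin{equation*}
\tag{3.1.1}
y=usx_0,\qquad s=\prod_i\nu_i(\phi_i),
\end{equation*}
where $u$ is a map to $U$, regular away from the roots of the $\phi_i$, with
$u(0)=1$.

\begin{lem}
Let $\phi_1,\dots,\phi_r\in1+\tau\Bk[\tau]$, and assume that
$\Phi=\prod\phi_i$ has no multiple root. Put $\phi=(\phi_i)$ and
$s=\prod\nu_i(\phi_i)$. There is a quasi-compact integral scheme $\SA$ and a
morphism $u:\SA\to LU$ such that $usx_0$ defines a morphism $\SA\to\vS$, whose
image lies in $\delta\iv(\phi)$ and meets every $\vG$-orbit in
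$\delta\iv(\phi)$. In particular $\delta\iv(\phi)\ne\emptyset$.
\end{lem}

\begin{proof}
For a root $a$ of $\phi_i$, put $z_a=\tau-a$. Let $\SA_a$ be the scheme of arcs
$\Spec\Bk[[z_a]]\to X$ which start at a smooth point of $D$ lying on $D_i$ and
are transversal to $D$. It is quasi-compact and integral, and so is
$\SA=\prod_a\SA_a$.

Let $(y_a)$ be a point of $\SA$ over an algebra $A$. We can write
$y_a=s_au_asx_0$ uniquely, with $s_a\in S(A[[z_a]])$ and $u_a\in U(A((z_a)))$.
We claim that there is $u\in U(A[\tau,\Phi\iv])$, depending functorially on
$(u_a)$, such that
\begin{equation*}
u(0)=1,\qquad u\in U(A[[z_a]])\,u_a\ \text{ for all } a.
\end{equation*}
For the additive group, take the sum of the polar parts of the $u_a$ and adjust
the constant. In general, choose a central root subgroup $U'$ of $U$. Solve the
problem in $U/U'$ by induction, lift the solution by a section of the morphism
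$U\to U/U'$, and correct it by an element of $U'$ using the additive case.

At each $a$, the map $usx_0$ differs from $y_a$ by an element of
$R(A[[z_a]])$. So it is regular on $\BA^1$ and lies in $\delta\iv(\phi)$.
Finally let $y'=u'sx_0\in\delta\iv(\phi)$, and take for $y_a$ the germs of
$y'$. Then $s_a=1$ and $u_a=u'$. Hence $u{u'}\iv$ has no poles, and belongs to
$\vG$.
\end{proof}

\para
In the rest of this section we fix a gallery $(J_j)$ and cylinders
$Y_{j+1}=P_jY_j$ satisfying the following.
\stm{3.3.1}{Each $Y_j$ is standard for $J_j$, of type $\la$. Moreover
$U(O)\subset U_0$ and $x_0\in Y_0$.}
Define the scheme-theoretic intersections
\begin{equation*}
W_j=Y_j\cap\vS,\qquad M_j=Y_j^{\circ}\cap\vS.
\end{equation*}
Then $W_j$ is an affine scheme of finite type, $M_j$ is open in it, and loop
rotation contracts $W_j$ to $x_0$.

The leading coefficient of $f(y)$ is invertible on $M_j$. So the pull-back of
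$D_i$ to $M_j\times\BA^1$ is finite and flat over $M_j$. Thus the degrees
$\beta_i=\deg\phi_i$ are locally constant on $M_j$. On each connected
component, $\delta$ is a morphism to the affine space $\BA^{\beta}$ of tuples of
polynomials with constant term 1 and degrees at most $\beta_i$. By (3.1.1),
\begin{equation*}
\tag{3.3.2}
M:=\bigcup_jM_j=\Bigl\{y\in\vS\ \Big|\ \sum_i(\deg\phi_i)\,\nu_i=-\la\Bigr\}.
\end{equation*}
If $\Pic(X)$ is finite, the $\nu_i$ are independent over $\BZ$, and so $\beta$
is constant on $M$.

\begin{lem}
We have $\wh Y_j\simeq\wh W_j\times\BD^{\infty}$ at $x_0$. The scheme $W_j$ is
reduced, $M_j$ is dense in it, and $\wt W_j=\wt Y_j\times_{Y_j}W_j$.
\end{lem}

\begin{proof}
Let $A$ be an Artin local algebra. A point of $X(A((t)))$ which reduces to
$x_0$ is uniquely of the form $bx_0$, where $b\in R(A((t)))$ reduces to 1. Use
$K=O\oplus\tau\Bk[\tau]$ and induction on the length of $A$. We find a unique
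factorization $b=b_+b_-$, where $b_+\in R(A[[t]])$ and $b_-\in R(A[\tau])$ both
reduce to 1, and $b_-$ equals 1 at $\tau=0$. Since $Y_j$ is stable under
$R(O)$, the action gives an isomorphism $\wh{R(O)}\times\wh W_j\simeq\wh Y_j$.
This is the first assertion.

By 1.4, the statements on reducedness and normalization hold near $x_0$. They
then hold everywhere, by loop rotation. We may assume that $g_{Y_j}$ is a
function on the factor $Y^{\flat}$ of a chart at $x_0$. It is not a zero
divisor there, and so, by flatness, it is not a zero divisor on the formal
scheme $\wh W_j\times\BD^n$ of Lemma 1.3. As $g_{Y_j}$ is an eigenfunction of
$R(O)$, it is not a zero divisor on $\wh W_j$. Every component of $W_j$
contains $x_0$, so $M_j$ is dense.
\end{proof}

\begin{lem}
\begin{enumerate}
\item[(i)] $M_j$ is smooth. It is equidimensional if $\Pic(X)$ is finite.
\item[(ii)] Let $C$ be a component of $M_j$. For all large $l$, the map
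$\delta$ is dominant and separable on the component of $M_l$ containing $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $y\in M_j(\Bk)$. Let $\SV$ be the vector bundle on $\BP^1$ which is
$y^*TX$ on $\BA^1$, and whose completed stalk at $t=0$ is the lattice
$T_yY_j^{\circ}=\Lie(U_jS(O))\cdot y$. Let $o$ be the point $\tau=0$. Since
$U(O)\subset U_j$, the action of $R$ gives a map
\begin{equation*}
\tag{3.5.1}
\Lie R\otimes\CO_{\BP^1}\to\SV,
\end{equation*}
which is an isomorphism at $o$. Hence $\SV$ is a sum of line bundles of degree
$\ge0$, and $H^1(\SV(-o))=0$. This says that $T_yY_j^{\circ}+T_y\vS=T_yLX$.

Both $Y_j^{\circ}$ and $\vS$ are formally smooth. So a point of $M_j$ over an
Artin algebra lifts along a small extension to each of them, and the two lifts
can be made equal by correcting them by tangent vectors. Thus $M_j$ is smooth at
$y$, with tangent space $H^0(\SV(-o))$, of dimension $\deg\SV$. Let
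$\sum m_iD_i$ be the divisor of the determinant of $\Lie R\otimes\CO_X\to TX$.
By (3.5.1),
\begin{equation*}
\deg\SV=\dim U_j/U(O)+\sum_im_i\beta_i.
\end{equation*}
This proves (i).

We show (ii). The bundle $\SV$ is generated by
$H^0(\SV)=\Lie R\oplus H^0(\SV(-o))$. So the map $R\times C\times\BA^1\to X$,
$(b,y,a)\mapsto b\,y(a)$, is smooth. The singular locus of $D$ is $R$-stable
and has codimension at least 2 in $X$. Hence a general curve $y\in C$ avoids
it. For such $y$ the natural map
\begin{equation*}
\tag{3.5.2}
T_y\vS=H^0(\BA^1,y^*TX(-o))\to\bigoplus_iH^0\bigl(y^*D_i,\,y^*\CO(D_i)\bigr)
=T_{\delta(y)}\BA^{\beta}
\end{equation*}
is surjective. On each $T_yM_l$ it is the differential of $\delta$.

Write an element of $T_y\vS$ as $(\xi+\zeta)\cdot y$, where $\xi$ and $\zeta$
are rational functions of $\tau$ with values in $\Lie U$ and $\Lie S$. By
subtracting from $\zeta$ an element of $\tau(\Lie S)[\tau]$, we can make it
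regular at $t=0$. This does not change the image under (3.5.2), since $S$
preserves each $D_i$. The new vector lies in $T_yM_l$ for large $l$. Hence
$\delta:M_l\to\BA^{\beta}$ is smooth at $y$ for large $l$.
\end{proof}

By Lemmas 3.4 and 3.5, $\Bk[\wt W_j]$ is the ring of regular functions on $M_j$
which are integral over $\Bk[W_j]$. It is graded in degrees $\ge0$, and we have
restriction maps $\Bk[\wt W_{j+1}]\to\Bk[\wt W_j]$. The following is the key
result.

\begin{prop}
Assume that $\Pic(X)\otimes\Bk=0$. Let $h$ be a function on $M$, homogeneous of
degree $d$, whose restriction to $M_j$ belongs to $\Bk[\wt W_j]$ for every $j$.
Then $h$ is the restriction of a polynomial function on $\vS$.
\end{prop}

\begin{proof}
We assume that the proposition holds in degrees less than $d$. First we show
\stm{3.6.1}{After adding a polynomial function of degree $d$, we may assume
that $h$ is $\vG$-invariant.}
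The group $\vG_j=\vG\cap U_j$ acts on $W_j$, and so on $\wt W_j$. It is an
affine space, whose coordinates are certain coefficients of the root
coordinates of $\gamma$. For large $j$ they include all the coefficients of
$\tau,\dots,\tau^d$. The action is compatible with the gradings, so
\begin{equation*}
h(\gamma y)=h(y)+\sum_pp(\gamma)h_p(y).
\end{equation*}
Here $p$ runs over the monomials of degree $1,\dots,d$ in these coefficients,
and $h_p$ satisfies the hypothesis of the proposition in degree $d-\deg p$. By
induction the $h_p$ are polynomial functions. Note also that $h(\gamma y)$
depends on $\gamma$ only modulo $\tau^{d+1}$.

For $y=usx_0$ as in (3.1.1), expand the root coordinates of $u\iv$ at $\tau=0$,
and truncate them after $\tau^d$. This defines $\gamma_y\in\vG$, whose
coefficients are homogeneous polynomial functions of $y$. So
$h'(y)=h(\gamma_yy)$ differs from $h$ by a polynomial function of degree $d$.
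For $\gamma\in\vG$ we have $\gamma_{\gamma y}\gamma\equiv\gamma_y$ modulo
$\tau^{d+1}$. Hence $h'$ is $\vG$-invariant, and (3.6.1) holds.

Next we show
\stm{3.6.2}{On each $M_j$, the function $h$ is integral over
$\delta^*\Bk[\BA^{\beta}]$.}
Suppose that this fails on a component $C$. Then $\Bk(C)$ has a discrete
valuation $v$ with $v\ge0$ on $\delta^*\Bk[\BA^{\beta}]$ and $v(h)<0$. Let $F$
be a finite extension of the completion, containing an element $c$ with
$v(c)>0$ and $v(c^dh)<0$. Apply the substitution $\tau\mapsto c\tau$ to the
generic point of $C$. We obtain $y\in M_j(F)$ such that $v(h(y))<0$, and such
that all non-constant coefficients of the $\phi_i$ have positive valuation.

Let $F^{\circ}$ be the valuation ring. Let
$F^{\circ}\langle\tau\rangle\subset F\langle\tau\rangle$ be the rings of power
series whose coefficients tend to 0. The $\phi_i$ are units in
$F^{\circ}\langle\tau\rangle$. So in (3.1.1) we have
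$s\in S(F^{\circ}\langle\tau\rangle)$ and $u\in U(F\langle\tau\rangle)$. Now
$U$ is an affine space, $F[\tau]$ is dense in $F\langle\tau\rangle$, and
$U(F^{\circ}\langle\tau\rangle)$ is an open subgroup of
$U(F\langle\tau\rangle)$. Approximating $u\iv$, we find $\gamma\in\vG(F)$ with
$\gamma u\in U(F^{\circ}\langle\tau\rangle)$. Then the polynomial curve
$\gamma y$ has all its coefficients in $F^{\circ}$. It belongs to $M_l(F)$ for
some $l$. Since $h$ is integral over $\Bk[W_l]$, we get
$h(y)=h(\gamma y)\in F^{\circ}$. This contradiction proves (3.6.2).

Take a general $\phi\in\BA^{\beta}$, so that $\deg\phi_i=\beta_i$ and Lemma 3.2
applies. As $\SA$ is quasi-compact, the map $\SA\to\vS$ factors through some
$M_l$. By (3.6.2), the pull-back of $h$ to the integral scheme $\SA$ is
algebraic over $\Bk$, hence constant. By $\vG$-invariance we conclude that
\stm{3.6.3}{$h$ is constant on $\delta\iv(\phi)$ for general
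$\phi\in\BA^{\beta}$.}
Let $C$ be a component of some $M_l$ on which $\delta$ is dominant and
separable. Then $h|_C$ is separably algebraic over $\Bk(\BA^{\beta})$, and has
degree 1 by (3.6.3). By (3.6.2), $h|_C=H\circ\delta$ for a polynomial $H$. By
(3.6.3), $H$ does not depend on $C$ or $l$. Such components cover $M$, by Lemma
3.5 (ii). Hence $h=H\circ\delta$ on $M$.

It remains to see that the coefficients of the $\phi_i$ are polynomial
functions. By (2.1.1) there is an integer $n>0$, invertible in $\Bk$, such that
$nD_i$ is the divisor of a function $f_i\in\Bk[X]$ with $f_i(x_0)=1$. Then
$\phi_i=f_i(y)^{1/n}$, and the binomial series gives the claim. The proposition
is proved.
\end{proof}

\section{Normality and rational singularities}

We first check that raising preserves codimensions. This is evident if $X$ is a
vector space, but in general a chart of an irreducible cylinder may be
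reducible.

\begin{lem}
Assume that $\Pic(X)$ is finite. Every $J$-stable irreducible cylinder is
equidimensional at each point. If $Z\subset Y$ are two such cylinders and $P$
raises both, then $\codim(PZ,PY)=\codim(Z,Y)$.
\end{lem}

\begin{proof}
Suppose that $P$ raises $Y$. On a chart of $PY$, the map $\pi$ comes from a
projective morphism $\pi^{\flat}:(P*Y)^{\flat}\to(PY)^{\flat}$ of schemes of
finite type. Charts are flat, so each component of the source is generically
finite over a component of the target. By (1.5.1) and 1.4 it follows that if
$Y$ is not equidimensional at a point $z$, then neither is $PY$.

If such points exist they form a cylinder, so we can take
$z=ust^{\mu}x_0\in X^{\circ}(K)$, with $u\in U(K)$ and $s\in S(O)$. Form the
sequence $Y_j$ of Lemma 2.4. For large $j$ we have $us\in J_j$, so $Y_j$ is not
equidimensional at $t^{\mu}x_0$. After translating by $t^{-\mu}$ and discarding
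the first terms, we are in the situation (3.3.1). By Lemma 3.4 and 1.4, $W_j$
is not equidimensional. This contradicts Lemma 3.5 (i).

Hence $\pi^{\flat}$ preserves local dimensions, both for $Y$ and for $Z$. So
$\codim(PZ,PY)$ is the codimension of $P*Z$ in $P*Y$, which is $\codim(Z,Y)$ by
(1.5.1).
\end{proof}

\para
Let $\SF_Y$ be the cokernel of the map from $\CO_Y$ to the direct image of
$\CO_{\wt Y}$, and define $\SF_{P*Y}$ similarly. The support of $\SF_Y$ is the
non-normal locus of $Y$. The fibre of $\wt{P*Y}$ over the base point of $P/J$
is $\wt Y$. So we have a morphism $\wt Y\to\wt{PY}$, and a map
$\SF_{PY}\to\SF_Y$. The next lemma is a local form of the argument in [B2,
Section 3].

\begin{lem}
Let $Y$ be a $J$-stable irreducible cylinder, and $Z$ an irreducible component
of its non-normal locus. Assume that $P$ raises $Z$. Then $P$ raises $Y$, and
$\SF_{PY}\to\SF_Y$ is surjective at every point $z\in Z(\Bk)$ such that $Jz$ is
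dense in $Z$. In particular, $PZ$ lies in the non-normal locus of $PY$.
\end{lem}

\begin{proof}
A connected group which stabilizes $Y$ stabilizes each component of its
non-normal locus. So $Z$ is $J$-stable, and $P$ raises $Y$. By Proposition 2.5,
$\pi$ is birational. Hence the direct image of the structure sheaf of
$\wt{P*Y}$ is that of $\wt{PY}$. By (1.5.2), the map
$\SF_{PY}\to\pi_*\SF_{P*Y}$ is surjective.

Let $\SG\subset\SF_{P*Y}$ be the subsheaf of sections supported on $P*Z$. We
have $Pz\not\subset Z$, since $Pz$ is dense in $PZ$. So $P*Z$ is finite over a
neighbourhood of $z$ in $PY$. It follows that the map from $\pi_*\SG$ to the
restriction $\SG|_Y$ of $\SG$ to the base fibre is surjective at $z$. The other
components of the non-normal locus of $Y$ are $J$-stable, so they do not
contain $z$. Hence $\SG=\SF_{P*Y}$ near the point $(J,z)$, and $\SG|_Y=\SF_Y$
near $z$. This proves the surjectivity.

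Such a point $z$ exists by Proposition 2.5. Thus $PY$ is not normal at $z$, and
so not along $PZ=\ol{Pz}$.
\end{proof}

We can now prove the main result.

\begin{thm}
Let $X$ be a smooth irreducible affine $G$-variety satisfying {\rm (0.3.1)}.
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] The closure in $LX$ of every Iwahori orbit in $X^{\bullet}(K)$ is
normal.
\item[(ii)] $\Pic(X)\otimes_{\BZ}\Bk=0$.
\end{enumerate}
If they hold and $\ch\Bk=0$, these closures have rational singularities.
\end{thm}

\para
By Proposition 2.5, the closures in question are the irreducible cylinders
stable under an Iwahori subgroup. We show that (ii) implies (i).

Consider triples $(J,Y,Z)$, where $Y$ is a $J$-stable irreducible cylinder and
$Z$ is a component of its non-normal locus. Suppose that such triples exist.
Call a triple {\it minimal} if $\codim(Z,Y)$ is as small as possible. Take a
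minimal triple $(J_0,Y_0,Z_0)$, and a gallery from $J_0$. We construct minimal
triples $(J_j,Y_j,Z_j)$ with $Z_{j+1}=P_jZ_j$, as follows.

\begin{enumerate}
\item[(a)] If $P_j$ raises $Z_j$, put $Y_{j+1}=P_jY_j$. By Lemmas 4.3 and 4.1,
$Z_{j+1}$ lies in the non-normal locus of $Y_{j+1}$, and the codimension is
unchanged. By minimality, $Z_{j+1}$ is a component of that locus.
\item[(b)] If $P_jZ_j=Z_j$, choose $p\in P_j$ with $pJ_jp\iv=J_{j+1}$, and put
$Y_{j+1}=pY_j$.
\end{enumerate}

By Lemma 2.4, $Z_j$ is standard for large $j$, say of type $\mu$, and from then
on $Y_{j+1}=P_jY_j$. By Lemma 2.4 again, $Y_j$ is standard for large $j$.
Translate everything by $t^{-\mu}$, and discard the first terms. Then (3.3.1)
holds, and $J_jx_0$ is dense in $Z_j$ for all $j$.

By Lemma 4.3, $\SF_{Y_{j+1}}\to\SF_{Y_j}$ is surjective at $x_0$. Since $Y_j$
is closed in $Y_{j+1}$, the map $\Bk[\wt Y_{j+1}]\to\Bk[\wt Y_j]$ is also
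surjective at $x_0$. We restrict to $\vS$ and use Lemma 3.4. It follows that the
restriction map
\begin{equation*}
\tag{4.5.1}
\Bk[\wt W_{j+1}]\to\Bk[\wt W_j]
\end{equation*}
is surjective at $x_0$. Its cokernel is a finitely generated graded module over
$\Bk[W_{j+1}]$, so (4.5.1) is surjective.

Thus every homogeneous element of $\Bk[\wt W_0]$ extends to a function $h$ on
$M$ as in Proposition 3.6. By that proposition it lies in $\Bk[W_0]$. So $W_0$
is normal, and $Y_0$ is normal at $x_0$ by Lemma 3.4 and 1.4. This contradicts
$x_0\in Z_0$. Hence (i) holds.

\para
Conversely, assume (i). By Lemma 3.2 there is a curve $y_1\in\vS(\Bk)$ which
meets every $D_i$. Apply Lemma 2.4 to $\ol{Jy_1}$. For large $j$, the cylinder
$Y_j$ contains $y_1$ and is stable under loop rotation, so it contains $x_0$.
Thus we may assume (3.3.1). Each $W_j$ is normal at $x_0$. Since loop rotation
contracts it to $x_0$, it is normal and irreducible. The pull-back of $D_i$ to
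$W_j\times\BA^1$ is a non-empty divisor with finite fibres over $W_j$. So it
dominates $W_j$, and $\beta_i\ge1$.

Let $a_i$ be the coefficient of $\tau$ in $\phi_i$. By Lemma 3.5 (ii), the
functions $a_1,\dots,a_r$ on $M_j$ are linearly independent for large $j$.
Since $\phi_i$ divides $f(y)$ and both have constant term 1, $a_i$ is integral
over $\Bk[W_j]$. So $a_i$ is an element of degree 1 in $\Bk[W_j]$. This means
that $a_i=\ell_i(y'(0))$ for a linear form $\ell_i$ on
$T_{x_0}X=\Lie U\oplus\Lie S$.

For large $j$, the group $\vG_j$ fixes $a_i$ and translates $y'(0)$ by
arbitrary elements of $\Lie U$. Hence $\ell_i$ vanishes on $\Lie U$. By
(3.1.1), the component of $y'(0)$ in $\Lie S$ is $\sum_ma_m\nu_m$. Therefore
$a_i=\sum_m\ell_i(\nu_m)a_m$, and $(\ell_i(\nu_m))$ is the identity matrix. So
the $\nu_m$ are independent in $\Lie S$, and (ii) follows from (2.1.1).

\para
Finally assume (i), (ii) and $\ch\Bk=0$. Let $P$ raise $Y$, and let
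$\pi^{\flat}$ be as in the proof of Lemma 4.1. It is birational, with normal
source and target. Let $\sigma$ be a resolution of the source, and put
$\SR^i=R^i\sigma_*\CO$. Then $\pi^{\flat}\sigma$ is a resolution of the target.
By (1.5.2), the Leray spectral sequence gives exact sequences
\begin{equation*}
0\to R^1\pi^{\flat}_*\SR^{i-1}\to R^i(\pi^{\flat}\sigma)_*\CO\to
\pi^{\flat}_*\SR^i\to0\qquad(i\ge1),
\end{equation*}
and $R^1\pi^{\flat}_*\SR^0=0$. This has two consequences.
\stm{4.7.1}{If $Y$ has rational singularities, so does $PY$.}
\stm{4.7.2}{If $P$ raises a component $Z$ of the non-rational locus of $Y$,
then $PZ$ lies in the non-rational locus of $PY$.}
For (4.7.2), note that $P$ raises $Y$, and take $z$ as in Lemma 4.3. Near the
point $(J,z)$, some $\SR^i$ with $i\ge1$ is non-zero and supported on $P*Z$.
Since $P*Z$ is finite over a neighbourhood of $z$, the sheaf
$\pi^{\flat}_*\SR^i$ is non-zero at $z$.

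Suppose that some $Y$ does not have rational singularities. By (4.7.2), the
construction of minimal triples in 4.5 works for the non-rational locus. It
gives, for all large $j$, a standard cylinder $Y_j$ which does not have
rational singularities. After a translation we may assume that the type is 0,
and we take $j$ so large that $U(O)\subset U_j$. Then $Y_j=\ol{J_jx_0}$, and it
contains $\ol{R(O)x_0}=X(O)$.

The cylinder $X(O)$ has smooth charts, and is stable under an Iwahori subgroup
$I\subset G(O)$. Take a minimal gallery of alcoves from that of $I$ to that of
$J_j$, with parahoric subgroups $P'_1,\dots,P'_m$. The affine root subgroup
acquired at each step lies in $J_j$. So $Y'=P'_m\cdots P'_1X(O)$ is contained
in $Y_j$, by (1.5.1). As $Y'$ is $J_j$-stable and contains $x_0$, we have
$Y'=Y_j$. By (4.7.1), $Y_j$ has rational singularities, a contradiction. This
completes the proof of Theorem 4.4.

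\rem
The hypothesis (0.3.1) cannot be replaced by sphericity alone, as a familiar
example shows. Let $GL_3$ act by congruence on the space $X$ of symmetric
matrices $(y_{ij})$. The subvariety $y_{11}=\det y=0$ is stable under a Borel
subgroup. It is the irreducible hypersurface
$y_{12}^2y_{33}-2y_{12}y_{13}y_{23}+y_{13}^2y_{22}=0$ in $\BA^5$, which is
singular along its divisor $y_{12}=y_{13}=0$. The arcs starting in it form a
non-normal cylinder, in every characteristic.

\section{Symmetric spaces and nilpotent cones}

\para
Let $X=H$ be a connected reductive group, and $G=H\times H$. The open Bruhat
cell gives (0.3.1). The order of $\Pic(H)$ is that of the fundamental group of
the derived group of $H$. The Iwahori orbit closures are the inverse images of
the Schubert varieties in the affine flag variety. So Theorem 4.4 gives a new
proof that these Schubert varieties are all normal exactly when $\ch\Bk$ does
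not divide that order ([F], [PR], [HLR]).

If $\ch\Bk=0$, the theorem also applies to the symmetric spaces
\begin{gather*}
SL_{2n}/Sp_{2n},\qquad Sp_{2a+2b}/(Sp_{2a}\times Sp_{2b}),\qquad
Spin_{n+1}/Spin_n\ \ (n\ge3),\\
E_6/F_4,\qquad F_4/Spin_9,
\end{gather*}
with $G$ simply connected. In each case $\Pic(X)=0$, since $G^{\theta}$ has no
non-trivial characters. Condition (0.3.1) holds since the centralizer in
$G^{\theta}$ of a maximal $\theta$-split torus is connected.

\begin{cor}
Assume {\rm (0.3.1)} and $\Pic(X)\otimes\Bk=0$. The following varieties are
normal, and have rational singularities if $\ch\Bk=0$.
\begin{enumerate}
\item[(i)] The closure in $X$ of any orbit of a Borel subgroup.
\item[(ii)] Any irreducible component, with its reduced structure, of any jet
scheme of a $G$-stable closed subscheme of $X$.
\end{enumerate}
\end{cor}

\begin{proof}
The map from $X(O)$ to a jet scheme of $X$ is a locally trivial fibration with
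fibre $\BA^{\infty}$. In both cases the inverse image of the variety is an
irreducible cylinder stable under an Iwahori subgroup.
\end{proof}

For first order jets of matrices of rank at most one, the Cohen--Macaulay
property of the principal component was proved by Jonov [J].

\para
Let $\Bk$ be arbitrary. Let $\Alt_N$ be the space of alternating matrices of
degree $N$, with $GL_N$ acting by $A\mapsto gA\,{}^tg$. Put
$\omega=\sum_{i=1}^ne_{2i-1}\wedge e_{2i}\in\Alt_{2n}$. Its stabilizer in the
upper triangular group is, as a scheme, the product of $n$ Borel subgroups of
$SL_2$. We list three modules which satisfy (0.3.1). In each case the stabilizer
scheme of $x_0$ in $R=US$ is trivial, and $\dim R=\dim X$.

\begin{enumerate}
\item[(a)] $X=\Mat_n\oplus\Bk^n$, where $GL_n\times GL_n$ acts by
$(A,v)\mapsto(g_1Ag_2\iv,g_1v)$. Here $R$ is the product of the lower and the
upper triangular group, and $x_0=(1,\sum e_i)$.
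\item[(b)] $X=\Alt_N\oplus\Bk^N$, with $G=GL_N$ and $R$ the upper triangular
group. If $N=2n$, put $x_0=(\omega,\sum_{i=1}^ne_{2i})$. If $N=2n+1$, use the
basis $e_0,\dots,e_{2n}$, and put $x_0=(\omega,\sum_{i=0}^ne_{2i})$.
\item[(c)] $X=\Alt_{2n}$, with $G=GL_{2n}$ and $x_0=\omega$. Here $U$ is block
unitriangular with blocks of size 2, and $S$ scales $e_1,e_3,\dots,e_{2n-1}$.
\end{enumerate}

Let $\ch\Bk=2$, and let $\theta$ be the involution of $G=GL_N$ in [DSY]. By
[DSY, Propositions 1.7 and 1.11], the reduced group $G^{\theta}$ is the
standard subgroup $Sp_{2n}$, for $N=2n$ or $2n+1$. So $G/G^{\theta}$ is the
open orbit in (c) if $N$ is even, and in (b) if $N$ is odd. In both cases it is
the locus where a Pfaffian does not vanish. Hence it is affine with trivial
Picard group, and we obtain the following.

\begin{cor}
For the symmetric spaces $G/G^{\theta}$ in characteristic $2$ of {\rm [DSY]},
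the closure of every Iwahori orbit and of every $G(O)$-orbit in
$L(G/G^{\theta})$ is normal.
\end{cor}

\para
We finally explain how nilpotent orbits enter. Let $\Bk$ be arbitrary again.
Let $E$ be the module (a), with $N=n$ and $\omega$ denoting the identity
matrix, or the module (b) with $N=2n$. Let $H$ be the stabilizer of $\omega$ in
$G$, so that $H=GL_n$ or $Sp_{2n}$. Put
\begin{equation*}
\SN=\{(x,v)\in E\mid x\omega\iv\text{ is nilpotent}\}.
\end{equation*}
This is the enhanced nilpotent cone of [AH] in case (a), and the exotic
nilpotent cone of [K1] in case (b). For the enhanced cone, the normality below
is the statement of [AHJ, Conjecture 1.1]. We deduce it from Theorem 4.4 by a
variant of Lusztig's embedding [L].

\begin{cor}
The closure of every $H$-orbit in $\SN$ is normal, and has rational
singularities if $\ch\Bk=0$.
\end{cor}

\begin{proof}
Let $G'$ be the semidirect product of $G$ with the vector group $\Bk^N$, where
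$w\in\Bk^N$ acts on $E$ by $(A,v)\mapsto(A,v+Aw)$. Define $\iota:E\to E(O)$ by
$\iota(x,v)=(t\omega-x,v)$, and consider
\begin{equation*}
\alpha:G'(O/t^m)\times E\to E(O/t^m),\qquad(g,e)\mapsto g\iota(e).
\end{equation*}
We have $\Lie G'(O)\cdot\iota(0)=tE(O)$ in every characteristic, so $\alpha$ is
smooth at $(1,0)$. The set of $e$ such that $\alpha$ is smooth at $(1,e)$ is
open. It is stable under scalars, since $\iota(ce)(t)=c\,\iota(e)(t/c)$. Hence
$\alpha$ is smooth everywhere.

Let $e=(x,v)\in\SN$ and $A=t\omega-x$. Since $A$ is invertible over $K$, the
orbit $G'(O)\iota(e)$ is $t$-adically open. So it is stable under translation
by $t^mE(O)$ for large $m$. Its closure is an irreducible $G(O)$-stable
cylinder $Y^{\flat}\times t^mE(O)$, where $Y^{\flat}$ is an orbit closure in
$E(O/t^m)$.

The $O$-module $O^N/AO^N$, together with the class of $v$, is an invariant of
this orbit. In case (b), so is the form
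$(a,b)\mapsto\operatorname{Res}_{t=0}({}^taA\iv b)\,dt$ on it. This module is
$\Bk^N$ with $t$ acting by $x\omega\iv$, and the form is $\omega\iv$. For
$e'\notin\SN$, the corresponding module has dimension less than $N$. It follows
that $\iota(e')\in G'(O)\iota(e)$ if and only if $e'\in He$. As $\alpha$ is
smooth, we get $\alpha\iv(Y^{\flat})=G'(O/t^m)\times\ol{He}$, and this variety
is smooth over $Y^{\flat}$. The corollary now follows from Theorem 4.4.
\end{proof}

\rem
Let $\ch\Bk=2$ and $N=2n$. By [DSY, Proposition 1.7], the unipotent variety
studied there is the nilpotent cone of $\mathfrak{sp}_{2n}$. Identify
$\mathfrak{sp}_{2n}$ with the space of symmetric matrices. Kato's map
$(x,v)\mapsto x+v\,{}^tv$ of [K2] is a finite bijective equivariant morphism
from the exotic cone onto this cone. By Corollary 5.6, each orbit closure
occurring in the Springer correspondence of [DSY] for even $N$ is therefore the
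image of a normal variety under a finite bijective morphism. In particular it
has only one branch at each point.

\end{document}
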